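\documentclass[12pt]{amsproc}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\poly}{k^{O(1)}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{On the existence of partition systems of every strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

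\begin{abstract}
An $s$-$(k,nk)$ partition system, in the sense of Cameron (1976), is a set of partitions of an $nk$-set into parts of size $k$ in which any $s$ disjoint $k$-sets occur together exactly once. We show that non-trivial partition systems exist for every $s$. More precisely, they exist whenever $n\ge(2s+1)^2$ and $k$ is sufficiently large and coprime to $s!$. This is an analogue of Baranyai's theorem for arbitrary strength. Our methods combine absorption with the geometry of numbers.
\end{abstract}

\maketitle

\section{Introduction}

A classical theorem of Baranyai \cite{Bar} says that the $k$-subsets of a set of size $nk$ can be arranged into partitions so that each of them is used exactly once. For $k=2$, such an arrangement is a 1-factorisation of $K_{2n}$. Cameron \cite[Ch.~7]{Cam} introduced the analogue of higher strength. An \emph{$s$-$(k,nk)$ partition system} is a set of partitions of an $nk$-set into $n$ parts of size $k$, such that any $s$ pairwise disjoint $k$-sets are parts of exactly one of these partitions. If $n\in\{s,s+1\}$, then the set of all partitions has this property, so we call a system \emph{non-trivial} if $n\ge s+2$.

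Counting gives no obstruction to existence, since the number of partitions of a system that contain $j\le s$ given parts is the integer $\prod_{i=j}^{s-1}\binom{(n-i)k-1}{k-1}$. Nevertheless, examples with $s\ge2$ are scarce. Cameron obtained $2$-$(2,2^a+2)$ partition systems from hyperovals, and Boros, Jungnickel and Vanstone \cite{BJV} constructed analogues of larger index for $s=k=2$. Bamberg and Klawuhn \cite{BK} characterised the systems with $k=2$ as Delsarte designs in the association scheme of perfect matchings and proved non-existence results; see also \cite{KK}. Their final open question asks what can be done for $k\ge3$, where there is no Gelfand pair to work with. Recent refinements of Baranyai's theorem, such as \cite{Katona}, remain at strength one. To the best of our knowledge, hyperovals give the only known infinite family of non-trivial systems with $s\ge2$, and it was not known whether $s$ can be arbitrarily large.

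Our main result settles this existence question.

\begin{Theorem}\label{thm:main}
Let $s\ge2$ and $n\ge(2s+1)^2$. There is an $s$-$(k,nk)$ partition system for every sufficiently large $k$ that is coprime to $s!$.
\end{Theorem}

In particular, there are infinitely many non-trivial partition systems of each strength. For $s=2$, the theorem says that if $n\ge25$ and $k$ is odd and large, then the edges of the Kneser graph on the $k$-subsets of an $nk$-set can be partitioned into maximum cliques. We stress that $n$ is fixed and $k$ grows, so we obtain nothing new for $k=2$.

Theorem \ref{thm:main} is a counterpart of the existence theorem for Steiner systems of Keevash \cite{Kee}, which was proved again in \cite{GKLO} and \cite{DP}. It asks for a decomposition into $n$-cliques of the $s$-uniform hypergraph whose edges are the families of $s$ disjoint $k$-sets. The decomposition theorems of those papers do not apply to this hypergraph. It is sparse, it has no clique on $n+1$ vertices, and its decomposable subgraphs satisfy exponentially many linear equations besides the usual congruences.

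We follow the outline of Delcourt and Postle \cite{DP}: reserve a random set, build an absorber for all its possible leftovers, and cover everything else by the nibble method. The main work lies in the absorber. In Section \ref{sec:signed}, we solve the problem with integer coefficients by a linear map of polynomial norm. Using the trades of Section \ref{sec:trades}, we deduce in Section \ref{sec:sparse} that a sparse random set of partitions generates every possible leftover with small coefficients. This step uses the subspace flatness theorem of Reis and Rothvoss \cite{RR}. The proof is completed in Section \ref{sec:systems}.

\section{Preliminaries}

In this section, we set up notation and state the results that we quote. Throughout, $s$, $n$ and $k$ are as in Theorem \ref{thm:main}. All constants, including those implied by $O(\cdot)$ and $\Omega(\cdot)$, depend only on $n$ and $s$.

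\subsection{Faces and partitions}

Let $V$ be a set of $nk$ points. A \emph{part} is a $k$-subset of $V$, and $X_j$ is the set of all unordered families of $j$ pairwise disjoint parts. The elements of $X=X_s$ are \emph{faces} and the elements of $Y=X_n$ are \emph{partitions}. Both sets have size $e^{O(k)}$, and $\Sym(V)$ is transitive on each.

A partition $P$ contains $r=\binom ns$ faces. We write $\partial P$ both for the set of these faces and for its characteristic vector. This defines a linear map $\partial\colon\Z^Y\to\Z^X$. Let $\Lambda$ be its image and let $\Lambda_\R$ be the real span of $\Lambda$. For $Z\subseteq X$, put $Y[Z]=\{P\in Y\mid\partial P\subseteq Z\}$. We call $Z$ \emph{decomposable} if it is a disjoint union of sets $\partial P$. Our goal is to show that $X$ is decomposable.

Every face lies in the same number $d$ of partitions, where $d|X|=r|Y|$ and $2^k\le d\le n^{nk}$. A uniformly random partition through a face contains a given further part with probability at most $(n-s)/\binom{(n-s)k}{k}$. Hence
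\begin{equation}\label{eq:codegree}
\text{two distinct faces lie in at most $2^{-k}d$ common partitions.}
\end{equation}

Let $\T=\R/\Z$, and let $\|a\|$ be the distance from $a$ to the nearest integer. We extend functions on faces linearly, so that $\varphi(\partial P)=\sum_{x\in\partial P}\varphi(x)$, and we put
\[
\Phi=\{\varphi\in\T^X\mid\varphi(\partial P)=0\text{ for all }P\in Y\}.
\]

\subsection{Probability}

An event holds \emph{with overwhelming probability} if it fails with probability $e^{-\Omega(k^2)}$. We may therefore intersect $e^{O(k)}$ such events. We use the inequalities of Chernoff and McDiarmid \cite{McD}. In particular, if $\xi$ is a sum of independent random variables with values in $[0,b]$, then
\begin{equation}\label{eq:chernoff}
\Prob(\xi>2\Ex\xi+k^2b)\le e^{-k^2}.
\end{equation}
We also need the following `nibble with reserves'.

\begin{Theorem}[Delcourt and Postle \cite{DP22}; see {\cite[\S2]{DP}}]\label{thm:nibble}
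For $r\ge2$ and $\zeta\in(0,1)$, there is $\zeta'>0$ such that the following holds for all large $\Delta$. Let $Z$ and $K$ be disjoint sets. Let $G_1$ be an $r$-uniform hypergraph on $Z$, and let $G_2$ be an $r$-uniform hypergraph on $Z\cup K$ whose edges each have exactly one vertex in $Z$. Suppose that
\begin{enumerate}[(i)]
\item all codegrees of $G_1\cup G_2$ are at most $\Delta^{1-\zeta}$;
\item all degrees of $G_1$ lie between $(1-\Delta^{-\zeta})\Delta$ and $\Delta$;
\item in $G_2$, the vertices of $Z$ have degree at least $\Delta^{1-\zeta'}$ and those of $K$ have degree at most $\Delta$.
\end{enumerate}
Then $G_1\cup G_2$ has a matching that covers $Z$.
\end{Theorem}

\subsection{Lattices}

Let $\Gamma$ be a lattice of full rank in a Euclidean space of dimension $m\ge1$, and let $\cB$ be a convex body with $\cB=-\cB$. The \emph{covering radius} $\mu(\Gamma,\cB)$ is the least $\mu$ for which $\Gamma+\mu\cB$ is the whole space. We write $\Gamma^*$ for the dual lattice, $\cB^\circ$ for the polar body, and $\Pi_W$ for the orthogonal projection onto a subspace $W$.

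\begin{Theorem}[Reis and Rothvoss \cite{RR}]\label{thm:RR}
There is an absolute constant $C$ such that
\[
\mu(\Gamma,\cB)\le C\log^3(2m)\max_W\left(\frac{\det\Pi_W\Gamma}{\vol\Pi_W\cB}\right)^{1/\dim W},
\]
where $W$ runs over the non-zero subspaces spanned by vectors of $\Gamma^*$.
\end{Theorem}

\begin{Corollary}\label{cor:covering}
If $|\Gamma^*\cap R\cB^\circ|\le2^{MR}$ for all $R>0$, then $\mu(\Gamma,\cB)=O(M\log^3(2m))$.
\end{Corollary}

\begin{proof}
Let $W$ be as above, of dimension $j$. Inside $W$, the dual of $\Pi_W\Gamma$ is $\Gamma^*\cap W$ and the polar of $\Pi_W\cB$ is $\cB^\circ\cap W$. By averaging, some translate of $\frac R2(\cB^\circ\cap W)$ contains at least
\[
(R/2)^j\vol(\cB^\circ\cap W)\det\Pi_W\Gamma
\]
points of $\Gamma^*\cap W$. Their differences lie in $R\cB^\circ$. Taking $R=j/M$ gives $\vol(\cB^\circ\cap W)\det\Pi_W\Gamma\le(4M/j)^j$. The Bourgain--Milman inequality \cite{BM} states that $\vol(\Pi_W\cB)\vol(\cB^\circ\cap W)\ge(c_0/j)^j$ for an absolute constant $c_0>0$. So the maximum in Theorem \ref{thm:RR} is at most $4M/c_0$.
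\end{proof}

\section{Signed partition systems}\label{sec:signed}

In this section, we allow partitions to have negative multiplicities, as Graver and Jurkat \cite{GJ} and Wilson \cite{Wil} did for block designs. We call a homomorphism between groups of the form $\Z^I$ \emph{short} if the image of every basis vector has $\ell^1$-norm at most $\poly$. Sums and compositions of boundedly many short maps are short.

\begin{Theorem}\label{thm:signed}
We have $\one_X\in\Lambda$, and there is a short map $h\colon\Z^X\to\Z^Y$ with $\partial h\partial=\partial$.
\end{Theorem}

\subsection{Squares and boxes}

Let $B$ be a part, and let $\tau,\tau'$ be disjoint transpositions, each exchanging a point of $B$ with a point outside $B$. The formal sum $(1-\tau)(1-\tau')B$ is a \emph{square}. Its support consists of $B$ and the two outside points. Multiplying out $s$ squares with pairwise disjoint supports gives an element of $\Z^X$, which we call a \emph{box}.

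\begin{Lemma}\label{lem:box}
Every box equals $\partial z$ for some $z\in\Z^Y$ with $\|z\|_1\le4^s$.
\end{Lemma}

\begin{proof}
Let the squares be $(1-\tau_a)(1-\tau_a')B_a$ for $1\le a\le s$. Since $n\ge3s$, we can extend $\{B_1,\dots,B_s\}$ to a partition $P$ in which the $2s$ outside points lie in different parts. Put $z=\prod_a(1-\tau_a)(1-\tau_a')P$. The product annihilates every face that is fixed by one of the transpositions. So a face of $P$ contributes to $\partial z$ only if, for each $a$, it contains $B_a$ or both of the parts holding the outside points of the $a$-th square. The only such face is $\{B_1,\dots,B_s\}$.
\end{proof}

\begin{Lemma}\label{lem:squares}
Let $w$ be an integer combination of parts contained in $U\subseteq V$, in which every point has total weight zero. Then $w$ is a signed sum of $O(k^2\|w\|_1)$ squares supported in $U$.
\end{Lemma}

\begin{proof}
We may assume that $|U|>k$. Fix a part $A\subset U$ and points $a_0\in A$ and $b_0\in U\setminus A$. For $a\in A$ and $b\in U\setminus A$, put $[a,b]=(a\,b)A-A$. Any part $B\subseteq U$ is $\tau_1\cdots\tau_jA$ for disjoint transpositions $\tau_i=(a_i\,b_i)$ of this kind, and
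\[
B-A-\sum_i[a_i,b_i]=\sum_{i<l}(1-\tau_i)(1-\tau_l)\tau_1\cdots\tau_{i-1}A
\]
is a sum of squares. Using the case $j=2$ in two ways shows that $[a,b]+[a_0,b_0]$ and $[a,b_0]+[a_0,b]$ differ by at most two squares. Hence, modulo $O(k^2)$ squares, $B$ is an integer combination of $A$, the elements $[a,b_0]$, and the elements $[a_0,b]$ with $b\ne b_0$. The point weights of these elements are linearly independent, so the combination obtained from $w$ is zero.
\end{proof}

\subsection{The shadow}

The \emph{shadow} is the linear map $S\colon\Z^X\to\Z^{X_{s-1}\times V}$ given by
\[
Sx=\sum_{B\in x}\sum_{v\in B}(x\setminus\{B\},v).
\]

\begin{Lemma}\label{lem:shadow}
There is a short map $f\colon\Z^X\to\Z^Y$ such that $\partial fL=L$ whenever $SL=0$.
\end{Lemma}

\begin{proof}
We apply the method of acyclic carriers to two complexes. The first, $\cC$, is defined over $\Z$. Its basis consists of the parts in degree $0$, the points and a symbol $\beta$ in degree $1$, and a symbol $\eta$ in degree $2$. The differential is
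\[
\delta B=\beta+\sum_{v\in B}v,\qquad\delta v=\eta,\qquad\delta\beta=-k\eta.
\]
The second, $\cC'$, is defined over $\Z[1/k]$ by setting $\beta=\eta=0$. Parts and points have the obvious supports in $V$, while $\beta$ and $\eta$ have empty support.

\emph{Local homotopies.} Let $O$ be a set of $k+1$ points, and fix distinct $o,o'\in O$. On the basis elements of $\cC$ whose support avoids $O$, define $\theta B=0$, $\theta\eta=o$, and
\begin{align*}
\theta v&=\bigl((O\setminus\{o,o'\})\cup\{v\}\bigr)-(O\setminus\{o'\}),\\
\theta\beta&=\sum_{a\in O\setminus\{o\}}(O\setminus\{a\})-(k-1)(O\setminus\{o\}).
\end{align*}
Then $\delta\theta v=v-o$ and $\delta\theta\beta=\beta+ko$. For $\cC'$, we replace $\theta v$ by $\theta v+k^{-1}\theta\beta$. In both cases, $\pi=1-\delta\theta-\theta\delta$ vanishes in positive degree, and $\delta\pi B=0$. By Lemma \ref{lem:squares}, $\pi B$ (or $k\pi B$ in the case of $\cC'$) is a signed sum of $\poly$ squares supported in $B\cup O$.

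In the $s$-th tensor power of either complex, the basis tensors whose factors have pairwise disjoint supports span a subcomplex, in which we work from now on. Let $O_1,\dots,O_s$ be disjoint $(k+1)$-sets with associated maps $\theta_a$ and $\pi_a$. On tensors avoiding these sets, put
\[
\Theta=\sum_{a=1}^s\pi_1\otimes\dots\otimes\pi_{a-1}\otimes\theta_a\otimes1\otimes\dots\otimes1.
\]
This map takes values in our subcomplex, and $\delta\Theta+\Theta\delta=1-\pi_1\otimes\dots\otimes\pi_s$. So if $\delta w=0$ and $w$ avoids the sets $O_a$, then
\begin{equation}\label{eq:local}
w=\begin{cases}\delta\Theta w&\text{if $w$ has positive degree},\\
(\pi_1\otimes\dots\otimes\pi_s)w&\text{if $w$ has degree }0.\end{cases}
\end{equation}

\emph{A global homotopy.} As $n\ge(2s+1)^2$, there are disjoint sets $V_0,\dots,V_{2s}\subseteq V$ of size $(2s+1)k$. For each basis tensor $e$ of degree $j$, choose $O_1,\dots,O_s$ inside $V_j\setminus\supp e$. This is possible because $|\supp e|\le sk$. Let $\Theta_e$ be the resulting map. By descending induction on $j$, define linear maps $w$ and $\sigma$ by
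\[
w(e)=e-\sigma\delta e,\qquad\sigma e=\Theta_ew(e)\quad\text{(the latter for $j\ge1$)}.
\]
Inductively, $w(e)$ is supported in $\supp e\cup V_{j+1}\cup\dots\cup V_{2s}$, so $\Theta_e$ applies to it. Also, $\delta\sigma+\sigma\delta=1$ in degree $j+1$, which gives $\delta w(e)=0$. If $j\ge1$, then \eqref{eq:local} gives $\delta\sigma e=w(e)$, and the induction continues. There are boundedly many steps, so all $\ell^1$-norms are $\poly$, and in the case of $\cC'$ all denominators divide a fixed power of $k$.

Let a bar denote the map from degree $0$ to combinations of faces that forgets the order of the factors. If $e$ has degree $0$, then \eqref{eq:local} shows that $\overline{w(e)}$ is a combination of boxes whose coefficients have total size $\poly$. These coefficients are integers for $\cC$, and have denominators dividing a fixed power $k^b$ for $\cC'$.

\emph{Conclusion.} Suppose that $SL=0$. In the case of $\cC$, let $\widetilde L$ be obtained by replacing each face in $L$ by the sum of its $s!$ orderings. Then $\delta\widetilde L=0$: the coefficients of the tensors containing a point are entries of $SL$, and those of the tensors containing $\beta$ are sums of such entries divided by $k$. Hence $s!L=\overline{w(\widetilde L)}$. Lemma \ref{lem:box} now gives a short map $f_1$, independent of $L$, with $\partial f_1L=s!L$.

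In the case of $\cC'$, the group $\Sym(s)$ acts on the subcomplex by permuting the factors with the usual signs, and it commutes with $\delta$. The factors of a basis tensor are distinct, so the action on basis tensors (up to sign) is free. We may therefore define $\sigma$ on one tensor in each orbit and extend it equivariantly, which preserves the properties above. No signs occur in degrees $0$ and $1$. So if $e_x$ is an ordering of the face $x$, then $\overline{\sigma\delta e_x}$ is a linear function of $Sx$. It follows that $L=\sum_xL(x)\overline{w(e_x)}$, and we obtain a short map $f_2$ with $\partial f_2L=k^bL$.

Since $k$ is coprime to $s!$, a combination of $f_1$ and $f_2$ with integer coefficients of size $\poly$ is the required map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:signed}]
We use induction on the strength, which we indicate by a subscript. The preceding lemmas hold for each strength from $1$ to $s$, and the theorem is trivial for strength $0$.

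For each $F\in X_{s-1}$, fix a point $v_F$ not covered by $F$, and put $(mL)(F)=(SL)(F,v_F)$. The map $m$ is short. Call $L\in\Z^{X}$ \emph{regular} if $(SL)(F,v)=(mL)(F)$ for all $F$ and all points $v$ not covered by $F$. For every $z\in\Z^Y$, the vector $\partial_sz$ is regular and $m\partial_sz=\partial_{s-1}z$.

Suppose that $L$ is regular and $mL\in\Lambda_{s-1}$. Then $L-\partial_sh_{s-1}mL$ is regular and is annihilated by $m$, so its shadow is zero. Thus the short map
\[
h_s=h_{s-1}m+f(1-\partial_sh_{s-1}m)
\]
satisfies $\partial_sh_sL=L$. This applies to every $L\in\Lambda_s$. It also applies to $\one_{X_s}$, which is regular with $m\one_{X_s}=\binom{(n-s+1)k-1}{k-1}\one_{X_{s-1}}$.
\end{proof}

We now average $h$ over the symmetric group. This device is familiar from proofs of coboundary expansion \cite{Gro,LMM}.

\begin{Corollary}\label{cor:stable}
For every $\varphi\in\T^X$, there is $\varphi_0\in\Phi$ such that
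\[
\frac1{|X|}\sum_{x\in X}\|\varphi(x)-\varphi_0(x)\|\le\frac{\poly}{|Y|}\sum_{P\in Y}\|\varphi(\partial P)\|.
\]
\end{Corollary}

\begin{proof}
For $g\in\Sym(V)$, the function $\varphi_g(x)=\varphi(x)-\varphi(g\partial hg^{-1}x)$ lies in $\Phi$, and
\[
\sum_x\|\varphi(x)-\varphi_g(x)\|\le\sum_x\sum_P|(hx)(P)|\,\|\varphi(\partial gP)\|.
\]
If $g$ is uniformly random, then so is $gP$. Taking expectations gives the result.
\end{proof}

\section{Trades}\label{sec:trades}

In this section, we construct the small configurations from which the absorber is made. They are modelled on the anti-edges, boosters and hinges used for Steiner systems in \cite{DP,DKP}.

\begin{Definition}
A \emph{petal} at a face $x$ is a set $\partial P\setminus\{x\}$ with $x\in\partial P$. A \emph{root} is a partition $P$ together with a petal $\alpha_x$ at each $x\in\partial P$. The faces of the root are those of $P$ and those in the petals. A \emph{core} for the root is a set $H\subseteq X$ together with lists $\cA^-$ and $\cA^+$ of partitions such that
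\begin{equation}\label{eq:core}
\sum_{P'\in\cA^-}\partial P'=\one_H,\qquad\sum_{P'\in\cA^+}\partial P'=\one_H+\sum_{x\in\partial P}\one_{\alpha_x}.
\end{equation}
\end{Definition}

Put $b=\lfloor k/(100nr)\rfloor$. Two faces are \emph{close} if their parts can be matched so that $|B\setminus B'|<\gamma k$ for each matched pair, and \emph{far} otherwise. We choose the constant $\gamma>0$ so small that $\gamma k\le b$, that at most $2^{b/2}$ faces are close to any face, and that at most $2^{b/2}$ parts $B'$ satisfy $|B\setminus B'|<\gamma k$ for any part $B$. Distinct faces of a partition are far.

\begin{Lemma}\label{lem:core}
There are constants $t$ and $c>0$ such that every root has a random core with the following properties.
\begin{enumerate}[(i)]
\item We have $|H|=t$, and the lengths of $\cA^\pm$ are constants.
\item The faces in $H$ are far from each other and from the faces of the root.
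\item For every face $y$, we have $\Prob(y\in H)\le e^{-ck}$.
\item The distribution of the core depends $\Sym(V)$-equivariantly on the root.
\end{enumerate}
\end{Lemma}

\begin{proof}
We label the parts of partitions by $1,\dots,n$. The letters $I$ and $J$ denote $s$-sets of labels, so that a labelled partition has an $I$-face for each $I$. An \emph{$I$-move} rearranges the labels on a set of points whose labels lie outside $I$. It does not change the $I$-face. A \emph{random $I$-move} chooses a uniformly random $b$-subset of each part with label outside $I$, and permutes the labels of these $n-s$ sets cyclically.

Suppose that we are given a labelled partition and an $I$-move for each $I$, on pairwise disjoint sets of points. Applying all subsets of the moves gives $2^r$ partitions, which form the vertices of a \emph{cube}. We give a vertex the sign $+$ or $-$ according as an even or odd number of moves is applied. An edge in direction $J$ \emph{carries} the common $J$-face of its two ends.

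Let $P_I$ be the partition that defines the petal at the $I$-face of $P$, labelled so that it agrees with $P$ on $I$. We proceed as follows.
\begin{enumerate}[(a)]
\item Form a cube on $P$ using random moves, conditioned to be disjoint. Let $P_I^0$ be the neighbour of $P$ in direction $I$.
\item For each $I$, transform $P_I^0$ into $P_I$ by at most $nk$ transpositions of points with labels outside $I$. Group these into $\ell=20n$ consecutive $I$-moves, each on at most $k/5$ points. Apply an independent random $I$-move to each of the $\ell-1$ intermediate partitions. Call the results $P_I^1,\dots,P_I^{\ell-1}$, and put $P_I^\ell=P_I$. Consecutive terms differ by an $I$-move on at most $k/4$ points.
\item For each $I$ and $1\le j\le\ell$, form a cube on $P_I^{j-1}$ whose $I$-move leads to $P_I^j$. Its other moves are random, conditioned on all the moves being disjoint.
\end{enumerate}
In every cube, the moves involve at most $k/3$ points in total.

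For $0\le j<\ell$, the vertex $P_I^j$ occurs in two cubes, with opposite signs. Delete both occurrences, and splice together the two edges at them in each direction. This gives an $r$-regular graph whose structure depends only on $n$ and $s$. Every edge joins vertices of opposite sign and carries a common face of its ends. The positive vertex $P$ is adjacent to the $r$ negative vertices $P_I$, and the other edges at $P_I$ carry the corresponding petal. Let $\cA^\pm$ list the remaining vertices of each sign, and let $H$ list the faces on the edges between them. Then \eqref{eq:core} holds with $H$ as a multiset of constant size $t$.

We expose the random choices in steps, one cube or one intermediate partition at a time. At the step when an entry of $H$ is first determined, it is the $J$-face of a partition to which a random $I$-move with $I\ne J$ has just been applied. Take $a\in J\setminus I$. Given all the other choices so far, the part with label $a$ determines the $b$-set that this move takes from it, and that set is uniform among the $b$-subsets of at least $k/2$ points. So, given the earlier steps, the entry takes any one value with probability $O(2^{-b})$. Hence, with probability $1-O(2^{-b/2})$, every entry is far from the faces of the root and from the entries of earlier steps. Similarly, with probability $1-O(2^{-b/2})$, every part of $P_I^{j-1}$ with label outside $I$ loses at least $\gamma k$ points on passing to $P_I^j$, for all $I$ and $j$. Indeed, one of these two partitions received a random $I$-move in (b) that is independent of the other.

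On these events, entries of the same step are also far. This is clear for an intermediate partition. In a cube, parts with different labels share at most $k/3$ points, so edges in different directions carry far faces. Two edges in the same direction $J$ differ by some $I$-move with $I\ne J$, so their parts with a label $a\in J\setminus I$ differ by at least $\gamma k$ points.

Conditioning on these events gives (i)--(iii). To obtain (iv), apply a uniformly random $g\in\Sym(V)$ to the root, perform the construction, and apply $g^{-1}$ to the result.
\end{proof}

Put $u=t+r(r-1)$. Let $\nu$ be the distribution of the following experiment. Choose a uniformly random root and a random core for it, and let $U$ be the union of $H$ and the petals. Also choose a uniformly random face $x$ of $P$ and a uniformly random entry $P'$ of the combined lists $\cA^\pm$. Note that $\partial P'\subseteq U$. Call the outcome \emph{generic} if the $r^2$ faces of the root are pairwise far. In that case, $|U|=u$ and $x\notin U$. By \eqref{eq:codegree}, the outcome is generic with probability $1-O(2^{b/2-k})$. By symmetry, $P'$ is uniform on $Y$ and is independent of this event.

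\begin{Definition}
The following $e^{O(k)}$ random sets of faces are called \emph{tests}.
\begin{enumerate}[(T1)]
\item For each face, a uniformly random petal at it; also a single uniformly random face of this petal.
\item For each root, the set $H$ of Lemma \ref{lem:core}.
\item For each partition $P'$, the sets $U\setminus\partial P'$ and $(U\setminus\partial P')\cup\{x\}$, where $\nu$ is conditioned on $P'$ and on the outcome being generic.
\end{enumerate}
Each test $E$ has a fixed size $|E|\le u$. For $0<\tau\le1$, a set $Z\subseteq X$ is \emph{$\tau$-typical} if $\frac12\tau^{|E|}\le\Prob(E\subseteq Z)\le2\tau^{|E|}$ for every test $E$.
\end{Definition}

After decreasing $c$, we may assume that $c\le1/2$, that an outcome of $\nu$ is generic with probability at least $1-e^{-ck}$, and that
\begin{equation}\label{eq:spread}
\Prob(y\in E)\le e^{-ck}\quad\text{for every test $E$ and every face $y$.}
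\end{equation}
Only (T3) needs an argument. A face $y$ that can occur there is far from all faces of $P'$, so it has a part $B$ with $|B\setminus B'|\ge\gamma k$ for all $B'\in P'$. Some $B'\in P'$ then satisfies $k/n\le|B\cap B'|\le(1-\gamma)k$. Hence the orbit of $y$ under the stabiliser of $P'$ has size at least $2^{\gamma k}/s$. The distribution of the test is invariant under this stabiliser, so \eqref{eq:spread} follows. The constant $c$ is fixed from now on.

\section{Sparse generating sets}\label{sec:sparse}

We now look for a sparse set of partitions that generates many vectors of $\Lambda$ with small coefficients. As in the work of Kuperberg, Lovett and Peled \cite{KLP} on designs of large index, we argue on the dual torus.

\begin{Definition}
Let $Z\subseteq X$ and $Q\subseteq Y[Z]$. We say that $Q$ \emph{controls} $Z$ with constant $\kappa$ if for every $\varphi\in\T^Z$ there is $\varphi_0\in\Phi$ such that
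\[
\sum_{x\in Z}\|\varphi(x)-\varphi_0(x)\|\le\kappa\sum_{P\in Q}\|\varphi(\partial P)\|.
\]
\end{Definition}

\begin{Lemma}\label{lem:dual}
Suppose that $Q$ controls $Z$ with constant $\kappa$, and let $L$ be supported on $Z$.
\begin{enumerate}[(i)]
\item If $L\in\Lambda$, then $L=\partial z$ for some $z\in\Z^Q$.
\item If $L\in\Lambda_\R$, then $L=\partial y$ for some $y\in\R^Q$ with $\|y\|_\infty\le\kappa\|L\|_\infty$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $L\in\Lambda$, then every $\varphi_0\in\Phi$ vanishes on $L$, so
\[
\|\varphi(L)\|\le\kappa\|L\|_\infty\sum_{P\in Q}\|\varphi(\partial P)\|\quad\text{for all }\varphi\in\T^Z.
\]
Thus every character that vanishes on $\partial\Z^Q$ vanishes on $L$, which proves (i). Taking $\varphi$ to be a small multiple of $\psi\in\R^Z$ gives $|\psi(L)|\le\kappa\|L\|_\infty\sum_{P\in Q}|\psi(\partial P)|$. By scaling and continuity, this holds for all $L$ in the rational subspace $\Lambda_\R\cap\R^Z$. Now (ii) follows from the separating hyperplane theorem.
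\end{proof}

\subsection{Typical sets}

The next lemma transfers Corollary \ref{cor:stable} from $X$ to a typical subset. Its constant is within a polynomial factor of the reciprocal of the degree, even when the subset is exponentially sparse.

\begin{Lemma}\label{lem:transfer}
There is an integer $W=\poly$ with the following property. If $Z$ is $\tau$-typical and $\tau^u\ge e^{-ck}$, then $Y[Z]$ controls $Z$ with constant $W/(\tau^{r-1}d)$.
\end{Lemma}

\begin{proof}
Let $\varphi\in\T^Z$, and put
\[
N=\frac1{\tau^r|Y|}\sum_{P\in Y[Z]}\|\varphi(\partial P)\|.
\]
We must find $\varphi_0\in\Phi$ with $\sum_{x\in Z}\|\varphi(x)-\varphi_0(x)\|\le\poly\tau|X|N$.

Independently for each $x\in X$, choose a petal $\alpha_x$ uniformly among the petals at $x$ that lie in $Z$. There are at least $\tau^{r-1}d/2$ of these. Define $\psi\in\T^X$ by $\psi(x)=-\sum_{y\in\alpha_x}\varphi(y)$. If $x\in Z$, then $\varphi(x)-\psi(x)=\varphi(\partial P)$ for a uniformly random $P\in Y[Z]$ through $x$. Therefore
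\begin{equation}\label{eq:first}
\Ex\sum_{x\in Z}\|\varphi(x)-\psi(x)\|\le2\tau|X|N.
\end{equation}
We claim that also
\begin{equation}\label{eq:second}
\Ex\,\frac1{|Y|}\sum_{P\in Y}\left(1+\frac{|\partial P\cap Z|}\tau\right)\|\psi(\partial P)\|=O(N).
\end{equation}
To see this, choose $P$ uniformly, form a root using the petals $\alpha_x$, and choose a random core conditioned on $H\subseteq Z$. By \eqref{eq:core},
\[
\psi(\partial P)=\sum_{P'\in\cA^-}\varphi(\partial P')-\sum_{P'\in\cA^+}\varphi(\partial P').
\]
By typicality for (T1) and (T2), the joint distribution of the root and the core has density $O(\tau^{-u})\one[U\subseteq Z]$ with respect to $\nu$. So the left side of \eqref{eq:second} is at most
\[
O(\tau^{-u})\,\Ex_\nu\Bigl[\bigl(1+\tau^{-1}\one[x\in Z]\bigr)\,\one[U\subseteq Z]\,\|\varphi(\partial P')\|\Bigr].
\]
Only $P'\in Y[Z]$ contribute. Given such a $P'$, typicality for (T3) shows that the product of the first two factors has expectation at most $4\tau^{u-r}+2\tau^{-1}e^{-ck}=O(\tau^{u-r})$. Here the second term accounts for the outcomes that are not generic. As $P'$ is uniform, \eqref{eq:second} follows.

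By Markov's inequality, we can fix the petals so that the bounds \eqref{eq:first} and \eqref{eq:second} hold without the expectations, up to a factor of $3$. Corollary \ref{cor:stable} gives $\varphi_0\in\Phi$ such that $\chi=\psi-\varphi_0$ satisfies $\sum_{y\in X}\|\chi(y)\|\le\poly|X|N$. For $x\in\partial P$, we have
\[
\|\chi(x)\|\le\|\psi(\partial P)\|+\sum_{y\in\partial P\setminus\{x\}}\|\chi(y)\|.
\]
Sum this over all pairs $(x,P)$ with $x\in\partial P\cap Z$. By typicality for the single faces in (T1), each $y$ occurs at most $2r\tau d$ times on the right. Using \eqref{eq:second} again, we obtain
\[
d\sum_{x\in Z}\|\chi(x)\|\le O(\tau|Y|N)+2r\tau d\sum_{y\in X}\|\chi(y)\|\le\poly d\tau|X|N.
\]
Together with \eqref{eq:first}, this proves the lemma.
\end{proof}

\subsection{Sampling}

Put $\zeta=c/(7n\log n)$, and let $\zeta'$ be given by Theorem \ref{thm:nibble}. Define
\[
\varepsilon=\min\left\{\frac c{6u},\frac{\zeta'}{2r}\right\},\qquad p=e^{-\varepsilon k},\qquad D=(2k^2W)^2.
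\]
Let $K\subseteq X$ contain each face with probability $p$, and let $Q_0\subseteq Y$ contain each partition with probability $D/(p^{r-1}d)$, all choices being independent. Put $Q=Q_0\cap Y[K]$.

For a test $E$, regard $\Prob_E(E\subseteq K)$ as a function of $K$. Changing the status of a face $y$ changes it by at most $\Prob(y\in E)$. By \eqref{eq:spread}, the squares of these bounds sum to at most $ue^{-ck}$. McDiarmid's inequality shows that the function is within $e^{-ck/3}$ of its mean with overwhelming probability. Since $p^u\ge e^{-ck/6}$, we then have
\begin{equation}\label{eq:K}
\Prob_E(E\subseteq K)=(1\pm e^{-ck/6})\,p^{|E|}\quad\text{for every test }E.
\end{equation}
In particular, $K$ is $p$-typical. By Chernoff's inequality, with overwhelming probability
\begin{equation}\label{eq:degrees}
\text{each face lies in at most $2Dp^{1-r}$ members of $Q_0$ and at most $2D$ members of $Q$.}
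\end{equation}

\begin{Lemma}\label{lem:sample}
With probability $1-o(1)$, the set $Q$ controls $K$ with constant $1$.
\end{Lemma}

\begin{proof}
Fix $K$ satisfying \eqref{eq:K}. For $\psi\in\R^K$, put $G(\psi)=\sum_{P\in Q}\|\psi(\partial P)\|$. The function $\|\cdot\|$ is 1-Lipschitz and vanishes at $0$. Let $\epsilon_P$ be independent random signs. The symmetrisation and contraction inequalities \cite[Lemma 6.3 and Theorem 4.12]{LT} give
\[
\Ex\sup_{\|\psi\|_1\le R}|G(\psi)-\Ex G(\psi)|\le4R\,\Ex\max_{x\in K}\Bigl|\sum_{P\in Q,\ x\in\partial P}\epsilon_P\Bigr|=O(R\sqrt{Dk}),
\]
because the maximum is over $e^{O(k)}$ sums, each of which has at most $2D$ terms with overwhelming probability. Apply Markov's inequality to the $O(k)$ powers of two $R$ between $1/2$ and $2|K|$. With probability $1-o(1)$, we get
\[
|G(\psi)-\Ex G(\psi)|\le k^2\sqrt D\,\|\psi\|_1
\]
whenever $1/2\le\|\psi\|_1\le|K|$. The bound extends to $\|\psi\|_1\le1/2$, where $G$ is homogeneous.

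Now let $\varphi\in\T^K$, and take $\varphi_0$ from Lemma \ref{lem:transfer}. Let $\psi\in[-\frac12,\frac12]^K$ represent $\varphi-\varphi_0$ on $K$. That lemma says that $\|\psi\|_1\le(W/D)\,\Ex G(\psi)$. Therefore
\[
\sum_{P\in Q}\|\varphi(\partial P)\|=G(\psi)\ge\bigl(D/W-k^2\sqrt D\bigr)\|\psi\|_1\ge\|\psi\|_1.\qedhere
\]
\end{proof}

\begin{Theorem}\label{thm:generate}
There is a positive integer $\rho=\poly$ such that the following holds with probability $1-o(1)$. For every $L\subseteq K$ with $\one_L\in\Lambda$, there is $z\in\Z^Q$ with $\partial z=\one_L$ and $\|z\|_\infty\le\rho$.
\end{Theorem}

\begin{proof}
Assume \eqref{eq:degrees} and the conclusion of Lemma \ref{lem:sample}, and regard $\partial$ as a map $\R^Q\to\R^K$. Lemma \ref{lem:dual} gives an integer solution $z_0$ and a real solution $y$ with $\|y\|_\infty\le1$. Let $\Gamma=\Z^Q\cap\ker\partial$, and let $\cB$ be the unit $\ell^\infty$-ball of $\ker\partial$. As $y-z_0\in\ker\partial$, it suffices to show that $\mu(\Gamma,\cB)\le\poly$ when $\Gamma\ne0$.

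Let $\Pi$ be the orthogonal projection onto $\ker\partial$. Since $\Gamma$ is a direct summand of $\Z^Q$, we have $\Gamma^*=\Pi\Z^Q$. Also, $\cB^\circ$ is the image under $\Pi$ of the unit $\ell^1$-ball. So any $w\in\Gamma^*\cap R\cB^\circ$ can be written as $w=\Pi a=\Pi v$ with $a\in\Z^Q$ and $\|v\|_1\le R$. Then $a-v=\partial^\top\psi$ for some $\psi\in\R^K$, and $\sum_{P\in Q}\|\psi(\partial P)\|\le R$. As $Q$ controls $K$ with constant $1$, there is $\psi'\in\R^K$ with $\|\psi'\|_1\le R$ such that $\partial^\top(\psi-\psi')$ is integral. Thus
\[
a-\partial^\top(\psi-\psi')=v+\partial^\top\psi'
\]
is an integer vector of $\ell^1$-norm at most $3DR$ that projects to $w$. It follows that $|\Gamma^*\cap R\cB^\circ|\le(2|Y|+1)^{3DR}$. Corollary \ref{cor:covering} applies with $M=O(Dk)$ and gives $\mu(\Gamma,\cB)=O(Dk^4)$.
\end{proof}

\section{Partition systems}\label{sec:systems}

In this section, we use cores to remove the negative coefficients in Theorem \ref{thm:generate}, and then we prove the main theorem.

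\subsection{The absorber}

\begin{Theorem}\label{thm:absorber}
There are disjoint sets $K,A\subseteq X$ such that $K$ satisfies \eqref{eq:K} and
\begin{enumerate}[(i)]
\item every test meets $A\cup K$ with probability at most $\poly p$;
\item $A\cup L$ is decomposable for every $L\subseteq K$ with $\one_L\in\Lambda$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Take $K$, $Q_0$ and $Q$ as above, and make the following further choices independently of them. For each $x\in X$, choose $2\rho D$ \emph{batches}, each consisting of $k$ independent uniformly random petals at $x$. For each $P\in Y$ and each way of selecting one of these petals at every face of $P$, choose a batch of $k$ independent random cores for the resulting root. Call a petal at $x$ \emph{active} if $x\in K$, and a core at $P$ \emph{active} if $P\in Q$.

\emph{The active sets are sparse.} Given a test $E$, let the \emph{weight} of a face $y$ be $\Prob(y\in E)$. The weights are at most $e^{-ck}$ and sum to at most $u$. We claim that, with overwhelming probability, the weights of $K$, of all active petals and of all active cores add up to at most $\poly p$.

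The contribution of $K$ and the petals is a sum of independent variables indexed by $x\in X$, each at most $\poly e^{-ck}$. By symmetry, its mean is at most $\poly p$, so \eqref{eq:chernoff} gives the claimed bound.

For the cores, let $\omega(P)$ be the expected weight of a random core at $P$ with uniformly random petals. Then $\omega(P)\le te^{-ck}$, and $\sum_{P\in Y}\omega(P)=O(|Y|/|X|)=O(d)$ by symmetry. By \eqref{eq:chernoff}, we have $\sum_{P\in Q_0}\omega(P)=O(Dp^{1-r})$ with overwhelming probability. Fix a set $Q_0$ that satisfies this and the first bound in \eqref{eq:degrees}. A greedy colouring splits $Q_0$ into at most $2rDp^{1-r}$ classes, such that partitions in one class have no common face. Within a class, the contributions of the partitions are independent. The contribution of $P$ is at most $\poly e^{-ck}$ and has mean at most $\poly p^r\omega(P)$. Applying \eqref{eq:chernoff} to each class bounds the total by $\poly(p+p^{1-r}e^{-ck})\le\poly p$. This proves the claim, simultaneously for all tests.

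\emph{Making them disjoint.} Call an active petal \emph{good} if it avoids $K$ and the active petals of all other batches. Call an active core \emph{good} if it avoids $K$, all active petals, and the active cores of all other batches. For a batch of petals, condition on $K$ and the other batches of petals. For a batch of cores, condition on all other choices. In either case, the set to be avoided is now fixed, and the members of the batch are independent copies of a test. So the probability that the claim holds and a given active batch has no good member is at most $(\poly p)^k=e^{-\Omega(k^2)}$.

We can therefore fix an outcome in which every active batch has a good member, and in which the claim, \eqref{eq:K}, \eqref{eq:degrees} and the conclusion of Theorem \ref{thm:generate} all hold. For $x\in K$, let $\deg x\le2D$ be the number of members of $Q$ through $x$, and keep one good petal from each of $\rho\deg x$ batches at $x$. For each root formed by some $P\in Q$ and kept petals, keep one good core. The kept petals and cores are pairwise disjoint and avoid $K$. Let $A$ be their union. Then (i) follows from the claim.

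\emph{Absorption.} Let $L$ be as in (ii), and let $z$ be given by Theorem \ref{thm:generate}. Take $\rho-z(P)\ge0$ copies of each $P\in Q$. A face $x\in K$ lies in exactly $\rho\deg x-\one_L(x)$ of these copies, so we can assign distinct kept petals at $x$ to them. If $x\notin L$, then all kept petals at $x$ are used. If $x\in L$, then one remains, and together with $x$ it forms the set of faces of a partition.

Each copy has now become a root, and these roots have pairwise disjoint petals. For each of them, the list $\cA^+$ of its kept core decomposes the union of that core and the petals. Every other kept core is decomposed by its list $\cA^-$. This is a decomposition of $A\cup L$.
\end{proof}

\subsection{Covering the remaining faces}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $K$ and $A$ from Theorem \ref{thm:absorber}, and put $Z=X\setminus(A\cup K)$. Then $Z$ is $1$-typical, so $Y[Z]$ controls $Z$ with constant $W/d$ by Lemma \ref{lem:transfer}. We first use this to find a very nearly regular subset of $Y[Z]$. This step plays the role of the boost lemma of \cite{GKLO}.

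We have $\one_X\in\Lambda$ by Theorem \ref{thm:signed}, and $\one_A\in\Lambda$ by Theorem \ref{thm:absorber}(ii) with $L=\varnothing$. So, modulo $\Lambda_\R$,
\[
\one_Z\equiv-\one_K\equiv\xi,\qquad\text{where}\quad\xi=\frac1{p^{r-1}d}\sum_{P\in Y[K]}\partial P-\one_K.
\]
The vector $\xi$ is supported on $K$, and $\|\xi\|_\infty\le e^{-ck/6}$ by \eqref{eq:K}. Each $x\in K$ is congruent to minus the average of the petals at $x$ that lie in $Z$. There are at least $d/2$ such petals, and each face of $Z$ lies in at most $d$ of them as $x$ varies over $K$. Hence $\xi\equiv\xi'$ for a vector $\xi'$ supported on $Z$ with $\|\xi'\|_\infty\le2e^{-ck/6}$.

The vector $\one_Z-\xi'-d^{-1}\sum_{P\in Y[Z]}\partial P$ lies in $\Lambda_\R$ and is supported on $Z$. Its entries have size at most $\poly p$ by Theorem \ref{thm:absorber}(i). By Lemma \ref{lem:dual}(ii), it equals $\partial y$ for some $y\in\R^{Y[Z]}$ with $\|y\|_\infty\le1/d$. Select each $P\in Y[Z]$ independently with probability $(1+dy(P))/2$. A face $x\in Z$ lies in an expected number $(1-\xi'(x))d/2$ of selected partitions. By Chernoff's inequality, there is a selection for which the sets $\partial P$ form a hypergraph $G_1$ on $Z$ with all degrees $(1\pm3e^{-ck/6})d/2$.

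Let $G_2$ consist of the sets $\partial P$ with one face in $Z$ and all other faces in $K$. We check the conditions of Theorem \ref{thm:nibble} for $\Delta=(1+3e^{-ck/6})d/2$. Since $\Delta\le n^{nk}$, we have $\Delta^{-\zeta}\ge e^{-ck/7}$. This gives (ii), and with \eqref{eq:codegree} it gives (i). By \eqref{eq:K}, each face of $Z$ has degree at least $p^{r-1}d/2$ in $G_2$. This exceeds $\Delta^{1-\zeta'}$, because $\varepsilon r\le\zeta'/2$ and $d\ge2^k$. An edge of $G_2$ through a face of $K$ contains a second face of $K$. So, by \eqref{eq:K} again, each face of $K$ has degree at most $2rpd\le\Delta$ in $G_2$. This gives (iii).

We obtain a set $L\subseteq K$ such that $Z\cup(K\setminus L)$ is decomposable. Then
\[
\one_L=\one_X-\one_A-\one_{Z\cup(K\setminus L)}\in\Lambda,
\]
so $A\cup L$ is decomposable by Theorem \ref{thm:absorber}(ii). Hence $X$ is decomposable, and the partitions in this decomposition form an $s$-$(k,nk)$ partition system.
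\end{proof}

\section{Open questions}

We finish with three questions that our method leaves open.
\begin{enumerate}
\item Is there an $s$-$(k,nk)$ partition system for every $n\ge s+2$ and all large $k$? The bound $n\ge(2s+1)^2$ and the coprimality of $k$ and $s!$ were used only in Section \ref{sec:signed}, so it would suffice to prove Theorem \ref{thm:signed} without them.
\item Can the set of all partitions be split into $s$-$(k,nk)$ partition systems when $k$ is large?
\item For fixed $s\ge3$ and fixed $k\ge2$, are there only finitely many $s$-$(k,nk)$ partition systems? Our proof needs each partition to have boundedly many faces, and gives no information here.
\end{enumerate}

\end{document}
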